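# A linear gap in the degree growth of rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how slowly the degrees of the iterates of a rational self-map of a projective variety can grow. We prove that in characteristic zero, and in any dimension, these degrees are either bounded or the largest of the first $N$ of them is at least $cN$ for some $c>0$. In particular, growth like $\log n$ or $\sqrt n$ never occurs. The proof uses the action of the map on divisorial valuations. Slow growth forces the minimum locus of a suitable log discrepancy function to be invariant, and this makes the map linear over a base of smaller dimension.

## Introduction

Let $X$ be a projective variety of dimension $d\ge1$, let $H$ be an ample divisor, and let $f\colon X\dashrightarrow X$ be a dominant rational map. We are interested in the sequences
$$\deg f^n=(f^n)^*H\cdot H^{d-1},\qquad D_N(f)=\max_{0\le n\le N}\deg f^n .$$
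Up to bounded factors, they depend neither on $H$ nor on the birational model. A birational map with bounded degrees has an iterate lying in an algebraic group. We ask how slowly the degrees can grow when they are not bounded.

For birational maps of surfaces the answer is known: the growth is bounded, linear, quadratic or exponential [DF]. The proof passes to a model on which pull-back commutes with iteration, and no such model is available in general. Whether unbounded sublinear growth can occur in higher dimension has remained open, see [Ur, CX]. Urech [Ur] proved that a polynomial endomorphism of affine $d$-space with unbounded degrees has $D_N\ge cN^{1/d}$. Cantat and Xie [CX] gave a lower bound on $D_N$ for all birational maps with unbounded degrees, which tends to infinity extremely slowly. Lonjou and Urech [LU] obtained a linear bound for maps that are not conjugate to a pseudo-automorphism of a possibly non-complete variety; this leaves out all polynomial automorphisms. For recent upper bounds, see [Hu]. Our main result is the optimal lower bound on $D_N$ in characteristic zero.

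**Theorem A.** *Let $f$ be a dominant rational self-map of a projective variety over an algebraically closed field of characteristic zero. Then either the sequence $\deg f^n$ is bounded, or there is $c>0$ such that $D_N(f)\ge cN$ for all $N$. In particular, if $\deg f^n=o(n)$, then $\deg f^n$ is bounded.*

The map $(x,y)\mapsto(x,xy)$ shows that the order of growth cannot be improved. To our knowledge, the theorem is new even for polynomial automorphisms.

Our approach has a parallel in the work of Gignac and Ruggiero [GR] on germs of surface singularities, which builds on [FJ, Fa]. They first find an invariant set of valuations and only then build a model adapted to the dynamics. The set is found from inequalities that the dynamics cannot worsen. The best constants comparing two valuations define a non-expanding angular distance [GR, §4.4], and the Jacobian formula makes the minimum locus of the log discrepancy invariant [GR, §6.2].

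Our setting is global. A finite-dimensional space $V$ of rational functions defines a function $Z_V$ on valuations, the maximal order of pole. A rational pluricanonical form $\Omega$ defines a log discrepancy $A_\Omega$. Let $t(V)$ be the best constant $t$ for which
$$A_\Omega+tZ_V\ge1$$
holds for some $\Omega$. The optimal forms define a fibration. We call *crepant* the valuations that are horizontal for this fibration and give equality. The following is a simplified version of Theorem 3.2.

**Theorem B.** *There is $\varepsilon_d>0$, depending only on $d$, with the following property. Let $f$ be a birational self-map of a uniruled complex projective variety of dimension $d$. Let $V$ define a generically finite map, and set $V_N=V+f^*V+\dots+(f^N)^*V$. Then either $1/t(V_N)\ge\varepsilon_dN$ for all $N$, or for some $N$ the fibration of $V_N$ and its set of crepant valuations are invariant under $f$.*

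Since $1/t(V_N)$ is controlled by degrees, slow growth forces the second alternative. For polynomial automorphisms, this gives a criterion involving finitely many iterates.

**Theorem C.** *Let $f$ be a polynomial automorphism of $\mathbb C^d$ with $D_N(f)<\varepsilon_dN$ for one value of $N$. Then there is an invariant subfield $L\subset\mathbb C(x_1,\dots,x_d)$, of transcendence degree less than $d$, over which the coordinates of all the iterates of $f$ span a finite-dimensional space.*

The main point in Theorem B is that $1/t(V)$ is an integer up to a fixed factor, and that once $t(V)$ is fixed, the other data can change only boundedly often as $V$ grows. We deduce this from the existence of minimal models [BCHM] and from Birkar's boundedness theorem [Bi]. The number $t(V)$ is the Fujita invariant, and its discreteness by way of boundedness is known from work on Fujita's spectrum conjecture [DC, HL]. The spaces $V_N$ appear in [Ur], and the count of contracted divisors in §5.1 is the argument of [CC, LU].

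The paper has six sections. In §1 we collect facts on valuations and degrees. In §2 we define the threshold and the crepant valuations, and study how they vary with $V$. Theorems B and C are proved in §3. In §4 we treat two classes of maps fibered over an automorphism, and in §5 we reduce Theorem A to them. Examples and open questions are gathered in §6.

## 1. Divisorial valuations, b-divisors, and degrees

This section fixes notation and records some elementary estimates. Since $X$, $H$ and $f$ are defined over a finitely generated field, we may work over $\mathbb C$. If $f$ has topological degree $e\ge2$, the Hodge inequality gives $\deg f^n\ge e^{n/d}H^d$, and Theorem A holds. From now on $f$ is therefore *birational*. The letter $C$ denotes constants independent of $n$ and $N$.

### 1.1. Valuations and b-divisors

Let $K=\mathbb C(X)$. A *model* is a normal projective variety with function field $K$. Let $\mathcal V$ be the set of valuations $\operatorname{ord}_E$, where $E$ is a prime divisor on a model. Let $\mathcal V(Y)\subset\mathcal V$ be the set of prime divisors of the model $Y$. The map $f$ permutes $\mathcal V$ by $(f_*v)(\phi)=v(f^*\phi)$.

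A *Cartier b-divisor* is a function $Z\colon v\mapsto v(D)$ on $\mathcal V$, where $D$ is a $\mathbb Q$-Cartier divisor on some model, which is said to *determine* $Z$. Nefness, bigness and intersection numbers are read on such models. The *trace* of $Z$ on a model $Y$ is $Z_Y=\sum_{E\in\mathcal V(Y)}Z(E)E$. We have $(f^*Z)(v)=Z(f_*v)$.

For a non-zero finite-dimensional $\mathbb C$-subspace $V\subset K$, set
$$Z_V(v)=-\min_{\phi\in V\setminus\{0\}}v(\phi).$$
This is a base point free Cartier divisor on any smooth model resolving the rational map defined by $V$. We say that $V$ is *big* if this map is generically finite. Clearly $Z_{V+V'}=\max(Z_V,Z_{V'})$.

A *twisted pull-back* is an operator $\tau\colon\phi\mapsto u\,f^*\phi$ on $K$, with $u\in K^*$. It satisfies
$$Z_{\tau V}(v)=Z_V(f_*v)-v(u).\tag{1.1}$$
The power $\tau^m$ is a twisted pull-back for $f^m$.

A *base* is a subfield $\mathbb C\subset L\subsetneq K$ that is algebraically closed in $K$. It is realized by a morphism $\pi\colon Y\to B$ from a model, with $\mathbb C(B)=L$ and with connected fibers of positive dimension. By the *fibers of $L$* we mean the general fibers of $\pi$. A valuation is *$L$-horizontal* if it vanishes on $L^*$, that is, if its center dominates $B$. The base is *invariant* if $f^*L=L$.

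### 1.2. Degrees

The following comparisons are standard, see for instance [Da].

**Lemma 1.1.** *Let $Z$ be a Cartier b-divisor.*

1. *If $Z_1,\dots,Z_{d-1}$ are nef, then $|(f^n)^*Z\cdot Z_1\cdots Z_{d-1}|\le C\deg f^n$. If $Z$ and all the $Z_i$ are nef and big, this intersection number is comparable to $\deg f^n$.*
2. *On a $\mathbb Q$-factorial model $Y$, the numerical class of $((f^n)^*Z)_Y$ has norm at most $C\deg f^n$.*
3. *The map $g$ induced on an invariant base $L\neq\mathbb C$ satisfies $\deg g^n\le C\deg f^n$.*

*Proof.* For large $C$, the classes $CH\pm Z$ and $CH-Z_i$ are pseudo-effective. Replacing $Z,Z_1,\dots,Z_{d-1}$ by $CH$ one at a time gives the inequality in (1). The comparison follows by symmetry.

For (2), we may assume that $Z$ is nef. The trace is then pseudo-effective, and the norm of a pseudo-effective class is bounded by a multiple of its degree.

For (3), let $A$ be ample on $B$ and $b=\dim B$. Apply (1) to $(f^n)^*\pi^*A\cdot(\pi^*A)^{b-1}\cdot H^{d-b}$. ∎

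**Definition 1.2.** The map $f$ is *bounded* if $\deg f^n$ is bounded, and *slow* if $\liminf_N D_N(f)/N=0$.

Theorem A says that slow maps are bounded. By Lemma 1.1, both notions are independent of $(X,H)$, so we take $X$ smooth. Iterates of a slow map are slow, and so are the maps it induces on invariant bases. If $f^m$ is bounded then so is $f$, by (1) applied to $(f^j)^*H$ for $0\le j<m$. We may therefore replace $f$ by an iterate whenever convenient.

### 1.3. Log discrepancy and the Jacobian formula

On a smooth model $Y$, let $A_Y(v)$ be the log discrepancy of $v\in\mathcal V$. It is a positive integer, equal to $1$ exactly when $v\in\mathcal V(Y)$.

A *form of weight $m\ge1$* is a non-zero rational section $\Omega$ of the $m$-th power of the canonical bundle. Set
$$A_\Omega(v)=1+\tfrac1m\operatorname{ord}_v\Omega,$$
where the order is computed on a smooth model on which $v$ is a divisor. Replacing $\Omega$ by a power does not change $A_\Omega$. For every smooth model $Y$,
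$$A_\Omega(v)=A_Y(v)+\tfrac1m v(\operatorname{div}_Y\Omega).\tag{1.2}$$
Since $f^*$ is an automorphism of $K$, the Jacobian formula takes the form
$$A_\Omega(f_*v)=A_{f^*\Omega}(v).\tag{1.3}$$

**Lemma 1.3.** *The symmetric difference of $\mathcal V(X)$ and $f_*^{-n}\mathcal V(X)$ has at most $C\deg f^n$ elements.*

*Proof.* Let $\Omega$ have weight $1$, write $K_X=\operatorname{div}_X\Omega$, and set
$$R_n=\operatorname{div}_X((f^n)^*\Omega)-((f^n)^*K_X)_X.$$
By (1.2) and (1.3), $A_X(f^n_*v)=1+v(R_n)$ for $v\in\mathcal V(X)$. So $R_n$ is an effective integral divisor, whose components are the elements of $\mathcal V(X)\setminus f_*^{-n}\mathcal V(X)$. Its degree is at most $C\deg f^n$ by Lemma 1.1.

The other half of the symmetric difference has the same cardinality. Indeed, on a smooth resolution of the graph of $f^n$, the two projections to $X$ have equally many exceptional divisors, namely the difference of the Picard numbers. ∎

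### 1.4. Two elementary gaps

**Lemma 1.4.** *Let $M$ be an automorphism of a finitely generated abelian group $\Gamma$. If $\liminf\|M^n\|/n=0$ on $\Gamma\otimes\mathbb R$, then $M$ has finite order.*

*Proof.* The eigenvalues have modulus at most $1$, so they are roots of unity by Kronecker's theorem. There is no Jordan block of size at least $2$. Hence a power of $M$ is the identity modulo torsion, and only finitely many automorphisms have this property. ∎

Let $(\mathcal B_i)_{i\in I}$ be a family of sets. Let $\sigma$ denote a permutation of $I$ together with bijections $\mathcal B_i\to\mathcal B_{\sigma(i)}$, so that $\sigma$ acts on $\prod_i\mathcal B_i$.

**Lemma 1.5.** *Let $o\in\prod_i\mathcal B_i$, and let $\delta_n$ be the number of indices at which $\sigma^no$ and $o$ differ. Assume that $\delta_1<\infty$ and $\liminf\delta_n/n=0$. Then there are a finite $\sigma$-invariant set $I_0\subset I$ and an element $o'$, differing from $o$ at finitely many indices, such that $\sigma o'=o'$ outside $I_0$.*

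*Proof.* Only finitely many orbits in $I$ contain an index where $\sigma o\ne o$. Let $I_0$ be the union of the finite orbits among them. Along each of the infinite ones, identify the sets $\mathcal B_i$ by means of $\sigma$. Then $o$ becomes a sequence indexed by $\mathbb Z$, equal to a constant $o_-$ near $-\infty$ and to a constant $o_+$ near $+\infty$. If $o_-\ne o_+$, then $\delta_n\ge n-C$, which is excluded. So finitely many changes make the sequence constant. ∎

## 2. Thresholds and crepant valuations

No dynamics is involved in this section. We fix a base $L$ with uniruled fibers, and attach three invariants to each big subspace $V\subset K$.

### 2.1. Definitions

**Definition 2.1.** Let $t\ge0$. A form $\Omega$ is *$(V,t)$-admissible* if
$$A_\Omega(v)+tZ_V(v)\ge1\quad\text{for every $L$-horizontal }v\in\mathcal V.$$

- The *threshold* $t(V)$ is the infimum of the $t$ for which an admissible form exists. A $(V,t(V))$-admissible form is called *optimal*.
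- The field $L(V)$ is the algebraic closure in $K$ of the field generated by $L$ and the quotients of optimal forms of equal weight.
- The set $\mathcal S(V)$ of *crepant valuations* consists of the $L(V)$-horizontal $v$ with $A_\Omega(v)+t(V)Z_V(v)=1$, where $\Omega$ is optimal.

We will see that optimal forms exist. If $\Omega,\Omega'$ are optimal of weights $m,m'$, then $\Omega^{m'}/\Omega'^{m}\in L(V)$. Hence $\mathcal S(V)$ does not depend on $\Omega$.

Let $\pi\colon Y\to B$ realize $L$, where $Y$ is smooth and determines $Z=Z_V$. By (1.2),
$$A_\Omega(v)+tZ_V(v)=A_Y(v)+v\bigl(\tfrac1m\operatorname{div}_Y\Omega+tZ\bigr).\tag{2.1}$$
So $\Omega$ is admissible exactly when $\frac1m\operatorname{div}_Y\Omega+tZ$ is effective on the generic fiber of $\pi$. Since $Z$ is big on that fiber, $t(V)$ is the least $t$ for which $K_Y+tZ$ is pseudo-effective over $B$.

**Lemma 2.2.** *Let $\pi\colon X\to B$ realize $L$, with $X$ smooth, and let $\gamma$ be the class of a free rational curve in a general fiber. Then $t(V)\,\bigl((Z_V)_X\cdot\gamma\bigr)\ge2$ for every big $V$. In particular, $t(V)>0$.*

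*Proof.* The class $\gamma$ meets horizontal prime divisors non-negatively, and has zero intersection with the others. If $\Omega$ is $(V,t)$-admissible, the horizontal coefficients of $\frac1m\operatorname{div}_X\Omega+t(Z_V)_X$ are non-negative. Thus $t\,(Z_V)_X\cdot\gamma\ge-K_X\cdot\gamma\ge2$. ∎

### 2.2. Minimal models and boundedness

We rely on the following two results.

**Theorem 2.3** ([BCHM, Theorem 1.2, Corollaries 1.4.2 and 3.9.2]). *Let $Y\to B$ be a morphism of normal projective varieties, and let $(Y,\Delta)$ be a $\mathbb Q$-factorial klt pair. Assume that the $\mathbb R$-divisor $\Delta$ is big over $B$ and that $K_Y+\Delta$ is pseudo-effective over $B$. Then the $(K_Y+\Delta)$-minimal model program over $B$ with scaling of an ample divisor terminates. On its output $(Y',\Delta')$, the divisor $K_{Y'}+\Delta'$ is semiample over $B$.*

**Theorem 2.4** ([Bi, Corollary 1.2]). *Fix $d$ and $\epsilon>0$. The projective varieties $G$ of dimension at most $d$ carrying a big boundary $\Delta$, with $(G,\Delta)$ $\epsilon$-lc and $K_G+\Delta\sim_{\mathbb R}0$, form a bounded family.*

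**Proposition 2.5.** *There are positive integers $q$ and $s$, depending only on $d$, such that the following hold for every big $V$.*

1. *The number $q/t(V)$ is an integer.*
2. *Optimal forms exist, and $L(V)$ is a base.*
3. *The base $L(V)$ is realized by a morphism $\psi\colon Y'\to S$ from a $\mathbb Q$-factorial model whose $\psi$-horizontal prime divisors are exactly the elements of $\mathcal S(V)$. The Picard group of the generic fiber of $\psi$ has rank at most $s$.*

*Proof.* Let $Y$, $B$ and $Z$ be as in (2.1), and write $t=t(V)$. Choose an integer $\ell\ge2t$ and a general, hence smooth, member $\Theta\in|\ell Z|$. Then $\Delta=(t/\ell)\Theta$ is big and $(Y,\Delta)$ is $\frac12$-lc.

Theorem 2.3 gives a $\mathbb Q$-factorial pair $(Y',\Delta')$, which is still $\frac12$-lc. It also gives a contraction $\psi\colon Y'\to S$ over $B$ such that
$$K_{Y'}+\Delta'\sim_{\mathbb R}\psi^*A_S,$$
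with $A_S$ ample over $B$. The divisor $K_Y+tZ$ is not big over $B$, since $t>0$ is minimal. Hence $\dim S<d$.

Let $G$ be the geometric generic fiber of $\psi$, and $e=\dim G$. Its ground field is abstractly isomorphic to $\mathbb C$, and Theorem 2.4 applies to it. So $G$ has a very ample divisor $A_G$ such that $A_G^e$ and the Betti number $b_2(G)$ are bounded in terms of $d$. Since $G$ is of Fano type, $H^1(G,\mathcal O_G)=0$, and $\operatorname{Pic}G$ has rank at most $b_2(G)$. The Picard group of the generic fiber embeds in $\operatorname{Pic}G$. This gives the bound $s$.

Let $\Gamma$ be a general complete intersection of $e-1$ members of $|A_G|$. It is a smooth curve in the smooth locus of $G$. Let $Z_G$ be the restriction to $G$ of the trace of $Z$ on $Y'$, which is a big integral Weil divisor. By adjunction,
$$0<t\,(Z_G\cdot\Gamma)=-K_G\cdot\Gamma\le(e-1)A_G^e+2 .$$
Both intersection numbers are integers. So $t$ is rational with bounded numerator, which proves (1).

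We can now take $A_S$ to be a $\mathbb Q$-divisor. For $m$ sufficiently divisible, the optimal forms of weight $m$ are the non-zero sections of $m(K_Y+tZ)$ on the generic fiber over $B$. They correspond to the non-zero sections of $mA_S$ on the generic fiber of $S\to B$. Therefore optimal forms exist and $L(V)=\mathbb C(S)$, which proves (2).

It remains to identify $\mathcal S(V)$. Let $\Omega$ be optimal, set $F=\frac1m\operatorname{div}_Y\Omega+tZ$, and let $v$ be $L(V)$-horizontal. There are three cases.

- If $v\notin\mathcal V(Y)$, then $A_Y(v)\ge2$, and $v$ is not crepant by (2.1).
- If $v$ is a divisor of $Y$ contracted on $Y'$, it lies in the stable base locus of $K_Y+\Delta$ over $B$. So $v(F)>0$, and $v$ is not crepant.
- Suppose $v\in\mathcal V(Y')$. The push-forward of $F$ to $Y'$ is effective and numerically trivial on the generic fiber of $\psi$, so it vanishes there. Hence $v$ is crepant.

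This proves (3). ∎

### 2.3. The case of equality

**Proposition 2.6.** *Let $V\subset V'$ be big subspaces.*

1. *We have $t(V')\le t(V)$.*
2. *If $t(V')=t(V)$, then $L(V)\subset L(V')$.*
3. *If moreover $L(V')=L(V)$, then*
$$\mathcal S(V')=\{v\in\mathcal S(V): Z_{V'}(v)=Z_V(v)\},$$
*and $\mathcal S(V)\setminus\mathcal S(V')$ has at most $s$ elements.*

*Proof.* Since $Z_V\le Z_{V'}$, a $(V,t)$-admissible form is $(V',t)$-admissible. This proves (1). If the thresholds have a common value $t$, optimal forms for $V$ are optimal for $V'$, which proves (2). For such a form and an $L$-horizontal $v$,
$$A_\Omega(v)+tZ_{V'}(v)\ge A_\Omega(v)+tZ_V(v)\ge1 .$$
As $t>0$, this gives the formula in (3).

Let $G_\eta$ and $G'_\eta$ be the generic fibers given by Proposition 2.5(3) for $V$ and $V'$. They are normal projective varieties over $L(V)$, with sets of prime divisors $\mathcal S(V)$ and $\mathcal S(V')$.

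Suppose that $\mathcal S(V)\setminus\mathcal S(V')$ has more than $s$ elements. Since $G_\eta$ is $\mathbb Q$-factorial, a non-zero integral combination of them is the divisor on $G_\eta$ of some $\phi\in K^*$. This function has no zeros or poles on $G'_\eta$. So it belongs to $L(V)$, and its divisor on $G_\eta$ is zero, a contradiction. ∎

## 3. Dynamics on valuation spaces

We now bring in the map. Let $L$ be an invariant base with uniruled fibers, and let $\tau=uf^*$ be a twisted pull-back.

### 3.1. Equivariance

**Lemma 3.1.** *For every big $V$,*
$$t(\tau V)=t(V),\qquad L(\tau V)=f^*L(V),\qquad \mathcal S(\tau V)=f_*^{-1}\mathcal S(V).$$

*Proof.* Let $t$ be rational and let $m$ be such that $mt\in\mathbb Z$. The map $\Omega\mapsto\Omega'=u^{mt}f^*\Omega$ is a bijection on forms of weight $m$. By (1.1) and the Jacobian formula (1.3),
$$A_{\Omega'}(v)+tZ_{\tau V}(v)=A_\Omega(f_*v)+tZ_V(f_*v).$$
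Since $f_*$ permutes the $L$-horizontal valuations, $\Omega$ is $(V,t)$-admissible if and only if $\Omega'$ is $(\tau V,t)$-admissible. Thresholds are rational, so the three identities follow. ∎

### 3.2. Construction of an invariant set of valuations

Set $\varepsilon_d=1/\bigl(qd(s+1)\bigr)$. Theorem B is the case $L=\mathbb C$, $u=1$ of the next statement.

**Theorem 3.2.** *Let $V$ be big, and set $V_N=V+\tau V+\dots+\tau^NV$. At least one of the following holds.*

1. *We have $1/t(V_N)\ge\varepsilon_dN$ for all $N$.*
2. *For some $N$, the base $L'=L(V_N)$ is invariant and $f_*\mathcal S(V_N)\subset\mathcal S(V_N)$. Moreover, $V$ lies in a finite-dimensional $L'$-subspace $W\subset K$ with $\tau W=W$.*

*Proof.* Consider the triples $T_N=(t(V_N),L(V_N),\mathcal S(V_N))$.

Assume first that $T_N\ne T_{N+1}$ for all $N$. The positive integers $q/t(V_N)$ are non-decreasing. On an interval where they are constant, the bases $L(V_N)$ increase, so they take at most $d$ values. On a subinterval where $L(V_N)$ is also constant, the sets $\mathcal S(V_N)$ decrease, and they take at most $s+1$ values by Proposition 2.6(3). Hence each value of $q/t(V_N)$ is taken at most $d(s+1)$ times. This gives
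$$\frac q{t(V_N)}\ge\frac{N+1}{d(s+1)},$$
and (1) holds.

Assume now that $T_N=T_{N+1}=(t,L',\mathcal S)$ for some $N$. The space $\tau V_N$ lies in $V_{N+1}$, and has threshold $t$ by Lemma 3.1. Proposition 2.6(2) gives $f^*L'=L(\tau V_N)\subset L'$. These two bases have the same transcendence degree, so they are equal.

We can therefore apply Proposition 2.6(3) to both inclusions $V_N\subset V_{N+1}$ and $\tau V_N\subset V_{N+1}$. It yields
$$\mathcal S\subset\mathcal S(\tau V_N)=f_*^{-1}\mathcal S,\qquad Z_{\tau V_N}=Z_{V_{N+1}}=Z_{V_N}\ \text{ on }\mathcal S.\tag{3.1}$$
Define
$$W=\{\phi\in K: v(\phi)\ge-Z_{V_N}(v)\text{ for all }v\in\mathcal S\}.$$
By Proposition 2.5(3), this is the space of sections of a Weil divisor on a normal projective variety over $L'$. So it is finite-dimensional over $L'$, and it contains $V$. For $\phi\in W$ and $v\in\mathcal S$, equations (1.1) and (3.1) give
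$$v(\tau\phi)=v(u)+(f_*v)(\phi)\ge v(u)-Z_{V_N}(f_*v)=-Z_{\tau V_N}(v)=-Z_{V_N}(v).$$
Thus $\tau W\subset W$. Since $\tau$ is injective and semilinear with respect to an automorphism of $L'$, we get $\tau W=W$. ∎

*Proof of Theorem C.* Take $X=\mathbb P^d$, $L=\mathbb C$, $\tau=f^*$, and $V=\langle1,x_1,\dots,x_d\rangle$. The trace of $Z_{V_N}$ on $X$ is $D_N(f)$ times the hyperplane at infinity. Lemma 2.2, applied to a line, gives $1/t(V_N)\le D_N(f)<\varepsilon_dN$. So the second alternative of Theorem 3.2 holds. ∎

## 4. Dynamics over a regular base

An invariant base $L$ is called *regular* if $L=\mathbb C(B)$, where $B$ is smooth and projective, and the induced map $g$ is an automorphism of $B$ fixing the numerical class of an ample divisor $A$. The base $L=\mathbb C$ is regular. In this section we prove Theorem A for two classes of maps with a regular base. We choose the smooth model $X$ so that $\pi\colon X\to B$ is a morphism.

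### 4.1. Non-uniruled fibers

The next proof is the usual argument showing that birational maps between minimal models are isomorphisms in codimension one.

**Proposition 4.1.** *If $f$ is slow and has a regular base with non-uniruled fibers, then $f$ is bounded.*

*Proof.* A smooth projective variety that is not uniruled has pseudo-effective canonical class [BDPP]. So $K_X$ is pseudo-effective over $B$. Run the $K_X$-minimal model program over $B$ with scaling of $H$. By Theorem 2.3, for each small $\epsilon>0$ it reaches a model on which $K+\epsilon H$ is semiample over $B$.

Only finitely many steps contract a divisor. Let $\pi'\colon X'\to B$ be a model occurring after all of these, and let $H'$ be the transform of $H$. Then $X'$ is terminal and $\mathbb Q$-factorial. For small rational $\epsilon>0$, the stable base locus of $K_{X'}+\epsilon H'$ over $B$ contains no divisor.

We claim that $f$ contracts no divisor of $X'$. Let $p_1,p_2\colon Y\to X'$ be a resolution, with $p_2=f\circ p_1$. Write $K_Y=p_i^*K_{X'}+F_i$, where $F_i$ is effective and its components are exactly the $p_i$-exceptional divisors. Suppose that $E$ is exceptional for $p_2$ but not for $p_1$.

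Choose an effective $\mathbb Q$-divisor $D'\sim_{\mathbb Q}K_{X'}+\epsilon H'+\pi'^*Q$ that does not contain $p_1(E)$, where $Q$ is a $\mathbb Q$-divisor on $B$. Then $D=p_1^*D'+F_1$ is effective and does not contain $E$. Write $p_1^*H'=p_2^*H''+F'$, with $F'$ exceptional for $p_2$. Since $\pi'p_2=g\pi'p_1$ and $g$ is an automorphism, $D-F_2-\epsilon F'$ is $\mathbb Q$-linearly equivalent to a pull-back under $p_2$. Therefore
$$D=p_2^*\,p_{2*}D+F_2+\epsilon F'.$$
For small $\epsilon$, the right side contains $E$ with positive coefficient. This contradiction proves the claim, and the same argument applies to $f^{-1}$.

Hence $f_*$ permutes $\mathcal V(X')$. So $f$ induces an automorphism $M$ of the lattice of Weil divisors of $X'$ modulo numerical equivalence, and $M^n$ is induced by $f^n$. By Lemma 1.1, $\|M^n\|$ is comparable to $\deg f^n$. Lemma 1.4 shows that $M$ has finite order, so $f$ is bounded. ∎

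### 4.2. Linear fibers and the angular distance

**Definition 4.2.** The map $f$ is *linear over* an invariant base $L$ if there are a twisted pull-back $\tau$ and a finite-dimensional $L$-subspace $W\subset K$ such that $\tau W=W$, and $K$ is algebraic over the field generated by $L$ and the quotients of elements of $W$.

Assume that $f$ is linear over a regular base $L$, and that $b=\dim B\ge1$. Let $r=\dim_LW$. For a prime divisor $D\subset B$, set $\deg D=D\cdot A^{b-1}$. Let $\mathcal O_D\subset L$ be its valuation ring and $z$ a uniformizer.

Two $\mathcal O_D$-lattices $\Lambda,\Lambda'$ in $W$ have bases of the form $(y_i)$ and $(z^{e_i}y_i)$, with $e_1\le\dots\le e_r$. We set
$$\rho_D(\Lambda,\Lambda')=e_r-e_1.$$
This is the logarithm of the product of the two best constants comparing the norms defined by $\Lambda$ and $\Lambda'$. It is a distance on homothety classes of lattices, the linear counterpart of the angular distance of [GR, §2.7].

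For families $\Lambda=(\Lambda_D)$ and $\Lambda'=(\Lambda'_D)$ of such classes that agree for almost all $D$, set
$$\rho(\Lambda,\Lambda')=\sum_D\rho_D(\Lambda_D,\Lambda'_D)\deg D.$$
The operator $\tau$ sends lattices at $D$ to lattices at $g^{-1}(D)$. It preserves $\rho$, because $g$ preserves degrees.

Fix an $L$-basis $w_1,\dots,w_r$ of $W$. Let $V$ be its span over $\mathbb C$, and let $\Lambda_D$ be its span over $\mathcal O_D$.

**Lemma 4.3.** *The sequence $\deg f^n$ is comparable to $1+\rho(\Lambda,\tau^n\Lambda)$.*

*Proof.* Write $\tau^nw_i=\sum_ja_{ij}w_j$ with $a_{ij}\in L$, and set
$$Q_n=-\sum_D\bigl(\min_{i,j}\operatorname{ord}_Da_{ij}\bigr)D.$$
This divisor is linearly equivalent to an effective one. At $D$, the exponents of the pair $(\Lambda,\tau^n\Lambda)$ satisfy $e_1=\min\operatorname{ord}_Da_{ij}$ and $\sum e_i=\operatorname{ord}_D\det(a_{ij})$. Since principal divisors have degree zero,
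$$\sum_D\sum_i(e_i-e_1)\deg D=r\deg Q_n .$$
Hence $\deg Q_n\le\rho(\Lambda,\tau^n\Lambda)\le r\deg Q_n$, and it suffices to compare $\deg f^n$ with $1+\deg Q_n$.

*Upper bound.* The b-divisor $Z_V+\pi^*A$ is nef and big. Its pull-back by $f^n$ is numerically equivalent to $Z_{\tau^nV}+\pi^*A$. Moreover $Z_{\tau^nV}\le Z_V+\pi^*Q_n$. Lemma 1.1(1) gives $\deg f^n\le C(1+\deg Q_n)$.

*Lower bound.* Let $E\subset X$ be a prime divisor dominating a prime divisor of $B$. We claim that there are constants $c_E$, zero for almost all such $E$, with
$$\operatorname{ord}_E\Bigl(\sum_ja_jw_j\Bigr)\le\min_j\operatorname{ord}_Ea_j+c_E\qquad\text{for all }a_j\in L.\tag{4.1}$$
Let $\xi_1,\dots,\xi_{d-b}$ be a commuting basis of the $L$-linear derivations of $K$. Their field of constants is $L$. By the generalized Wronskian criterion, the vectors $(\xi^\alpha w_1,\dots,\xi^\alpha w_r)$ span $K^r$. So there are $K$-linear combinations $\delta_j$ of the operators $\xi^\alpha$ with $\delta_j(\sum_ia_iw_i)=a_j$ for all $a_i\in L$.

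Let $\xi$ be an $L$-linear derivation that is regular along $E$. Write a uniformizer of $\pi(E)$ as $z=x^e\eta$, where $x$ is a local equation of $E$, $e\ge1$, and $\eta$ is a unit. From $\xi z=0$ we get $e\,\xi x/x=-\xi\eta/\eta$. Hence $\xi x/x$ is regular, and $\xi$ does not decrease $\operatorname{ord}_E$. It follows that each $\xi_i$ decreases $\operatorname{ord}_E$ by at most its order of pole along $E$. So $\delta_j$ decreases $\operatorname{ord}_E$ by a bounded amount, which is zero for almost all $E$. This proves (4.1).

By (4.1), $Z_{\tau^nV}(E)\ge(\pi^*Q_n)(E)-c_E$ for these divisors. If $E$ is horizontal, then $Z_{\tau^nV}(E)=Z_V(E)$, because both spaces span $W$ over $L$. The remaining prime divisors of $X$ have zero intersection with $\gamma=(\pi^*A)^{b-1}\cdot H^{d-b}$. Therefore
$$C\deg f^n\ge Z_{\tau^nV}\cdot\gamma\ge\pi^*Q_n\cdot\gamma-C\ge\deg Q_n-C.\qquad∎$$

**Proposition 4.4.** *If $f$ is slow and linear over a regular base, then $f$ is bounded.*

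*Proof.* If $L=\mathbb C$, the nef and big class of $Z_W$ is invariant by (1.1), and $f$ is bounded by Lemma 1.1. Assume $b\ge1$.

By Lemma 4.3, the families $\Lambda$ and $\tau^n\Lambda$ differ at no more than $C\deg f^n$ divisors. Lemma 1.5 provides a family $\Lambda'$, at finite distance from $\Lambda$, that is $\tau$-invariant outside a finite $g$-invariant set $I_0$. Since $\tau$ is an isometry, $\rho(\Lambda',\tau^n\Lambda')$ and $\rho(\Lambda,\tau^n\Lambda)$ differ by at most $2\rho(\Lambda,\Lambda')$.

After passing to an iterate, $g$ fixes each $D\in I_0$. It then suffices to bound $\rho_D(\Lambda'_D,\tau^n\Lambda'_D)$ for each such $D$. We know that this sequence is at most $C\deg f^n$.

Let $\mathcal E_n\subset\operatorname{End}_LW$ be the $\mathcal O_D$-lattice of endomorphisms that map $\tau^n\Lambda'_D$ into itself. Then $\mathcal E_{n+1}=\tau\mathcal E_n\tau^{-1}$. In adapted bases one sees that
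$$\mathcal E_n\subset z^{-m}\mathcal E_0\iff\rho_D(\Lambda'_D,\tau^n\Lambda'_D)\le m.\tag{4.2}$$
Set $\mathcal F_N=\mathcal E_0+\dots+\mathcal E_N$. By (4.2), the length of $\mathcal F_N/\mathcal E_0$ is at most $Cr^2D_N(f)$. Since $f$ is slow, $\mathcal F_{N+1}=\mathcal F_N$ for some $N$. Then $\tau\mathcal F_N\tau^{-1}\subset\mathcal F_N$, so $\mathcal F_N$ contains every $\mathcal E_n$. We conclude by (4.2). ∎

## 5. Dynamics of slow maps

In this section we show that a slow map falls under one of the two cases of §4. Throughout, $f$ is slow.

### 5.1. An invariant set of prime divisors

**Lemma 5.1.** *There is a set $\mathcal D\subset\mathcal V$ with $f_*\mathcal D=\mathcal D$ whose symmetric difference with $\mathcal V(X)$ is finite.*

*Proof.*By Lemma 1.3, we may apply Lemma 1.5 with $I=\mathcal V$, $\mathcal B_v=\{0,1\}$, and $o$ the indicator function of $\mathcal V(X)$. Let $\mathcal D$ be the set of $v\notin I_0$ with $o'_v=1$. ∎

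Let $L_1$ be the algebraic closure in $K$ of the function field of the image of the Albanese map. Let $\mathcal P$ be the group of algebraically trivial divisors on $X$, viewed as b-divisors. Both are independent of the smooth model, so both are invariant under $f^*$. Since $\operatorname{Pic}^0X$ is pulled back from the Albanese variety,
$$\text{each }P\in\mathcal P\text{ agrees with a principal divisor on the $L_1$-horizontal valuations.}\tag{5.1}$$

Assume that $L_1\ne K$. Consider the group of relative units
$$U=\{\phi\in K^*: v(\phi)=0\text{ for all $L_1$-horizontal }v\in\mathcal D\},$$
and let $L_0$ be the algebraic closure of $L_1(U)$ in $K$. Both $U$ and $L_0$ are invariant under $f^*$.

We blow up $X$ so that $\mathcal D\subset\mathcal V(X)$ and, if $L_0\ne K$, so that $L_0$ is realized by a morphism from $X$. The set $\partial=\mathcal V(X)\setminus\mathcal D$ is finite. We take $H$ very ample on this model.

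### 5.2. The two possibilities for the units

**Lemma 5.2.** *If $L_0=K$, then an iterate of $f$ is linear over $L_1$.*

*Proof.* A function with no $L_1$-horizontal zeros or poles on $X$ belongs to $L_1$. So the $L_1$-horizontal valuations in $\partial$ embed $U/L_1^*$ in a lattice.

For $\phi\in U$, the b-divisors $\pm\operatorname{div}\phi$ are bounded above by an effective Cartier b-divisor. Lemma 1.1(1) then gives $|v((f^n)^*\phi)|\le C\deg f^n$ for $v\in\partial$. By Lemma 1.4, some iterate $f^m$ acts trivially on $U/L_1^*$.

Let $\phi_1,\dots,\phi_r\in U$ generate this group. The $L_1$-span of $1,\phi_1,\dots,\phi_r$ is invariant under $(f^m)^*$. As $L_0=K$, it satisfies Definition 4.2. ∎

**Lemma 5.3.** *If $L_0\ne K$ and the fibers of $L_0$ are uniruled, then an iterate of $f$ is linear over some base.*

*Proof.* The first step is to choose a twisted pull-back. The group $\operatorname{NS}(X)/\langle\partial\rangle$ is the quotient of the free abelian group on $\mathcal D$ by the restrictions to $\mathcal D$ of the elements of $\mathcal P$. So $f^*$ induces an automorphism $M$ of this group, and $M^n$ sends the class of a divisor $Z$ to that of $((f^n)^*Z)_X$. By Lemmas 1.1(2) and 1.4, $M$ has finite order. Replacing $f$ by an iterate, we may assume that $M$ is the identity.

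There is then $P\in\mathcal P$ with $f^*H-P=H$ on $\mathcal D$. By (5.1), choose $u\in K^*$ whose divisor agrees with $P$ on the $L_1$-horizontal valuations. Set $\tau=uf^*$ and $V=H^0(X,\mathcal O_X(H))\subset K$, so that $Z_V=H$.

We now bound the poles of $\tau^nV$. Define b-divisors by $H_0=H$ and $H_{n+1}=f^*H_n-P$. By induction:

- $H_n=H$ on $\mathcal D$;
- $H_n-(f^n)^*H$ belongs to $\mathcal P$;
- $H_n=Z_{\tau^nV}$ on the $L_1$-horizontal valuations.

The divisor $(H_n)_X-H$ is therefore supported on $\partial$. Its class in $\operatorname{NS}(X)_{\mathbb Q}$ has norm at most $C\deg f^n$. Using a linear section of the map from $\mathbb Q^\partial$ onto its image in $\operatorname{NS}(X)_{\mathbb Q}$, we write
$$(H_n)_X-H=P_n+F_n,\qquad P_n,F_n\in\mathbb Q^\partial,$$
where $P_n$ has trivial class and the coefficients of $F_n$ are at most $C\deg f^n$ in absolute value.

A positive multiple of $P_n$ lies in $\mathcal P$ and vanishes on $\mathcal D$. By (5.1), it agrees on the $L_1$-horizontal valuations with the divisor of an element of $U$. Since $U\subset L_0$, the divisor $P_n$ has no $L_0$-horizontal component.

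Let $V_N=V+\dots+\tau^NV$. We have shown that, on the $L_0$-horizontal prime divisors of $X$,
$$Z_{V_N}=\max_{n\le N}H_n\le H+C\,D_N(f)\sum_{E\in\partial}E .$$
By Lemma 2.2, the thresholds over $L_0$ satisfy $1/t(V_N)\le C\,D_N(f)$. Since $f$ is slow, the first alternative of Theorem 3.2 fails. The second alternative provides $L'$ and $W$. As $W$ contains the big space $V$, the map $f$ is linear over $L'$. ∎

### 5.3. Proof of Theorem A

We use Weil's regularization theorem in the following form [We, HZ]: *a bounded birational map has an iterate that is birationally conjugate to an automorphism of a smooth projective variety.* By Lemmas 1.1 and 1.4, a further iterate fixes every numerical divisor class.

We show by induction on $d$ that a slow map $f$ is bounded. Let $L$ be a base invariant under an iterate of $f$. Either $L=\mathbb C$, or the map induced on $L$ is slow by Lemma 1.1(3), and hence bounded by induction. In both cases, $L$ is a regular base for some iterate of $f$.

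By Propositions 4.1 and 4.4, it now suffices to find, for some iterate, an invariant base that has non-uniruled fibers or over which the iterate is linear. There are four cases.

*Case 1.* $L_1=K$. The Albanese map is generically finite, so $X$ is not uniruled. We take $L=\mathbb C$.

*Case 2.* $L_1\ne K$ and $L_0=K$. Lemma 5.2 applies.

*Case 3.* $L_0\ne K$ has non-uniruled fibers. We take $L=L_0$.

*Case 4.* $L_0\ne K$ has uniruled fibers. Lemma 5.3 applies.

So slow maps are bounded. An unbounded map thus satisfies $\liminf D_N(f)/N>0$. Since every $D_N(f)$ is positive, this gives the constant $c$. ∎

## 6. Examples and remarks

### 6.1. A polynomial automorphism with linear growth

Let $f(x,y,z)=(y+xz,\,x,\,z)$. Then $\deg f^n=n+1$, so Theorem A is also sharp for polynomial automorphisms in every dimension $d\ge3$.

Take $L=\mathbb C$, $\tau=f^*$ and $V=\langle1,x,y,z\rangle$. Every $V_N$ spans the same space $W=\langle1,x,y\rangle$ over $\mathbb C(z)$. It generates a vector bundle of rank $3$ and degree $N+1$ on the $z$-line. On the associated projective bundle $\pi\colon Y\to\mathbb P^1$,
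$$K_Y+3Z_{V_N}\sim\pi^*\mathcal O(N-1).$$
Thus $t(V_0)=4$, and $t(V_N)=3$ for $N\ge1$. The base is $L(V_1)=\mathbb C$, and $L(V_N)=\mathbb C(z)$ for $N\ge2$. From then on, the crepant valuations are the curves of the projective plane over $\mathbb C(z)$. In Lemma 4.3, all the growth comes from the divisor $z=\infty$.

### 6.2. Other sources of growth

The other places where we used slowness also correspond to actual maps with unbounded degrees.

- For $(x,y)\mapsto(x+1,\,y+1/x)$, the number of contracted curves grows linearly, and the conclusion of Lemma 5.1 fails.
- The map $(x,y)\mapsto(x,xy)$ acts by a non-trivial unipotent matrix on the units of the torus modulo constants, which is the behavior excluded in Lemma 5.2.
- On the square of an elliptic curve, $(x,y)\mapsto(x,x+y)$ has infinite order on the Néron–Severi group, and its degrees grow quadratically.

### 6.3. Individual iterates and uniformity

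Theorem A bounds the running maximum $D_N(f)$. It implies that an unbounded map has $\deg f^n\ge cn$ for infinitely many $n$, but we have not proved this for every $n$. Also, the constant $c$ depends on $f$, in contrast with $\varepsilon_d$.

**Question 6.1.** Is there $c_d>0$ such that every unbounded birational self-map of $\mathbb P^d$ satisfies $\deg f^n\ge c_dn$ for all $n$?

### 6.4. Positive characteristic

The bounds of [Ur, CX] hold over any field. Our proof needs characteristic zero for resolution of singularities, for Theorems 2.3 and 2.4, and for the derivations in Lemma 4.3.

**Question 6.2.** Does Theorem A hold in positive characteristic?
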